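\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ps}{\mathcal{P}_s}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title{Closed orbits on symmetric spheres without dynamical convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53D40, 37J46, 58E05}
\keywords{Closed orbits, Reeb flows, lens spaces, Smith theory, dynamical convexity}

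\begin{abstract}
We study Reeb flows on the standard contact sphere $S^{2n+1}$ that commute with a finite cyclic group of rotations. We prove that a contact form invariant under multiplication by $e^{2\pi i/m}$, $m\geq 4$, has at least $n+1$ symmetric simple closed orbits, provided that its symmetric orbits are non-degenerate. The bound is sharp, and no convexity or index condition is imposed. The same holds for most free linear actions of large prime order. The proof rests on an identity between the symmetric orbits and the weights of the action. We also construct, in every dimension, strongly dynamically convex forms invariant under the Hopf action which are arbitrarily $C^{1,\kappa}$-close to the round form, $\kappa<1$, and are not contactomorphic to any convex form.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

Ginzburg and Macarini \cite{GM} proved two theorems about contact forms with symmetry on the standard contact sphere $S^{2n+1}$. The first gives $n+1$ simple closed Reeb orbits under an index condition called strong dynamical convexity. The second gives, for $n\geq2$, a dynamically convex form with antipodal symmetry that no equivariant contactomorphism makes convex. In this paper we return to both problems. For a large family of cyclic groups, we obtain $n+1$ orbits with no index condition at all, assuming instead that the symmetric orbits are non-degenerate. The orbits we find are themselves symmetric. In the second theorem, we remove the equivariance and the restriction on $n$ while keeping the example close to the round sphere.

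Every contact form on the standard sphere is conjectured to have at least $n+1$ simple closed orbits. This is known for $n=1$ \cite{CGH,GHHM}. In higher dimensions it was proved for convex hypersurfaces with antipodal symmetry by Liu, Long and Zhu \cite{LLZ}, and with cyclic symmetry by Liu \cite{Li}. After \cite{GM}, \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} proved it for all dynamically convex forms, that is, forms whose closed orbits have Conley--Zehnder index at least $n+2$. For non-degenerate forms weaker conditions suffice. One can exclude a few small values of the index \cite{GGM,DLLW,AM}, or require, as Fan and Zhao \cite{FZ} do, that all mean indices have absolute value at least one. Without such a condition only two orbits are known to exist in general, even for non-degenerate forms \cite{HL}.

Less is known about symmetric orbits. Abreu, Liu and Macarini \cite{ALM} asked whether a form invariant under a free linear action of $\Z_m$ always has $n+1$ of them. They found one in general and two under dynamical convexity. Theorem \ref{thm:mult} answers their question for non-degenerate forms and the actions listed there. To our knowledge, it is the first result that gives $n+1$ orbits in every dimension from a finite symmetry and non-degeneracy alone.

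As for convexity, Chaidez and Edtmair \cite{CE1,CE2} showed in all dimensions that dynamically convex forms need not be contactomorphic to convex ones. The examples of \cite{GM} have a further feature: they are $C^1$-close to the round form. Theorem \ref{thm:example} combines the two properties, with the best possible H\"older exponent.

\subsection{Symmetric orbits}
\label{sec:symmetric}

We begin with the conventions and notation needed to state the results.

\medskip
\noindent\textbf{Sign and index conventions.}
We equip $\C^{n+1}$, $n\geq1$, with the real inner product and the Liouville form $\lambda_0=\frac12\sum(q_j\,dp_j-p_j\,dq_j)$. Hamilton's equation is $\dot z=i\nabla H(z)$. A contact form $\alpha$ on the sphere is identified with the restriction of $\lambda_0$ to a starshaped hypersurface $\Sigma_\alpha$, and is called convex if $\Sigma_\alpha$ is. The symbol $\mu$ denotes the lower semicontinuous extension of the Conley--Zehnder index. For $y\notin\Z$, set
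\[
\sigma(y)=\tfrac12-(y-\lfloor y\rfloor).
\]
This function is odd and $1$-periodic. The path $e^{2\pi iyt}$, $t\in[0,1]$, has index $2\lfloor y\rfloor+1=2y+2\sigma(y)$.
\medskip

Let $m\geq2$ and let $G=\Z_m$ act on the sphere by the powers of
\[
g=\operatorname{diag}\big(e^{2\pi i\ell_0/m},\dots,e^{2\pi i\ell_n/m}\big).
\]
The \emph{weights} $\ell_j$ are integers prime to $m$, so the action is free. Let $\alpha$ be $G$-invariant. A closed orbit is \emph{symmetric} if $G$ preserves its image, and $\Ps$ is the set of symmetric simple closed orbits. These correspond to the simple closed orbits in the lens space $S^{2n+1}/G$ that generate its fundamental group.

Let $\ga\in\Ps$. Its image in the lens space has a minimal period $\tau_\ga$ and a linearized return map $P_\ga$. The minimal period of $\ga$ is $m\tau_\ga$, and there is a unique $h_\ga\in\Z_m^\times$ with
\[
g\ga(t)=\ga(t+h_\ga\tau_\ga).
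\]
We call $\ga$ \emph{strongly non-degenerate} if all its iterates are non-degenerate. Equivalently, no eigenvalue of $P_\ga$ is a root of unity. In this case, set $\ep_\ga=\sign\det(I-P_\ga)$, and call $\ga$ \emph{alternating} if $m$ is odd and $\det(I+P_\ga)<0$. Finally, define odd functions on $\Z_m^\times$ by
\[
\sigma_h(a)=\sigma(ah/m),\qquad
\sigma_\ga=\begin{cases}\sigma_{h_\ga}-\sigma_{h_\ga/2}&\text{if $\ga$ is alternating,}\\ \sigma_{h_\ga}&\text{otherwise.}\end{cases}
\]
Here $h\in\Z_m^\times$, and the division by two takes place in $\Z_m$.

\subsection{Main results}

Our multiplicity result is the following.

\begin{theorem}
\label{thm:mult}
Assume that one of these conditions holds:
\begin{itemize}
\item[(i)] $m\geq4$ and all weights are equal;
\item[(ii)] $m$ is a prime power, and $\ell_i+\ell_j\not\equiv0$ and $\ell_i+2\ell_j\not\equiv0 \pmod m$ for all $i,j$.
\end{itemize}
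Let $\alpha$ be a $G$-invariant contact form on $S^{2n+1}$ whose symmetric simple orbits are strongly non-degenerate. Then $\#\Ps\geq n+1$.
\end{theorem}

Nothing is assumed about indices or about non-symmetric orbits. Irrational ellipsoids show that the bound is sharp. For fixed $n$ and prime $m$, condition (ii) fails only for a fraction $O(1/m)$ of the weight vectors.

\begin{corollary}
For $m\geq 4$, every non-degenerate contact form on the standard lens space $L^{2n+1}(m;1,\dots,1)$ has at least $n+1$ simple closed orbits, each generating the fundamental group.
\end{corollary}

Theorem \ref{thm:mult} follows from an identity which is valid for all $m$ and all weights.

\begin{theorem}
\label{thm:identity}
Let $\alpha$ be a $G$-invariant contact form such that $\Ps$ is finite and consists of strongly non-degenerate orbits. Then every $\ga\in\Ps$ has positive mean index, and
\begin{equation}
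\label{eq:identity}
\sum_{\ga\in\Ps}\ep_\ga\,\sigma_\ga(a)=\sum_{j=0}^n\sigma_{\ell_j}(a)\qquad\text{for all } a\in\Z_m^\times .
\end{equation}
\end{theorem}

Unlike the resonance relation of Viterbo \cite{Vi}, this identity involves neither periods nor mean indices. The positivity assertion should be compared with \cite[Theorem B]{CGG2}, which rules out negative mean indices for non-degenerate flows with finitely many simple orbits.

\begin{remark}
We do not settle the multiplicity conjecture. Theorem \ref{thm:mult} also does not contain the multiplicity theorems of \cite{GM,CGG1}, which allow degenerate orbits; our proof uses non-degeneracy in an essential way. For the antipodal map, \eqref{eq:identity} reads $0=0$. For $m=3$ and equal weights, it gives $\#\Ps\geq(n+1)/2$, and $\#\Ps\geq n+1$ if no orbit is alternating.
\end{remark}

We turn to convexity. Following \cite{GM}, a form is \emph{strongly dynamically convex} if it is dynamically convex and its symmetric simple orbits satisfy $\mu+b_--b_+\geq n+2$. Here $b_\pm\geq0$ count certain blocks in the normal form of the return map at the eigenvalue one. We only need that they vanish when this eigenvalue is semisimple, and that they are at most one for a shear of rank one. Let $\beta$ be the round form, whose Reeb flow is the Hopf action of period one.

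\begin{theorem}
\label{thm:example}
For every $n\geq1$ and $\kappa\in(0,1)$, there are smooth contact forms $\alpha$ on $S^{2n+1}$, arbitrarily $C^{1,\kappa}$-close to $\beta$, with the following properties.
\begin{itemize}
\item[(i)] The form $\alpha$ is invariant under the Hopf action, and in particular under the antipodal map.
\item[(ii)] Every closed orbit satisfies $\mu\geq n+2$ and $\mu+b_--b_+\geq n+2$.
\item[(iii)] There is no contactomorphism $\varphi$ for which $\varphi^*\alpha$ is convex.
\end{itemize}
\end{theorem}

Forms that are $C^2$-close to $\beta$ are convex, so the range of $\kappa$ is optimal. The theorem strengthens the non-convexity assertions of \cite[Theorems 1.8 and 1.10]{GM}. The obstruction is that of \cite{CE2}, and the construction is modelled on the three-dimensional ones in \cite{ABHS,CE1}. The new point is the proximity to $\beta$ in all dimensions.

\subsection{Organization of the paper}
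Section \ref{sec:background} sets up the Morse theory and states three lemmas. Theorem \ref{thm:mult} is derived from Theorem \ref{thm:identity} in Section \ref{sec:mult}, and the latter is proved in Section \ref{sec:identity}. The three lemmas are proved in Section \ref{sec:technical}. Section \ref{sec:example}, which is independent of the rest, contains the proof of Theorem \ref{thm:example}.

\section{Background on Morse theory for twisted loops}
\label{sec:background}

\subsection{Finite-dimensional reduction}
\label{sec:reduction}

Let $H\colon\C^{n+1}\to\R$ be positively homogeneous of degree two, with $H^{-1}(1)=\Sigma_\alpha$. It is $G$-invariant, and its flow $\phi^t$ restricts to the Reeb flow on $\Sigma_\alpha$. Fix a Lipschitz constant $\Lambda$ for $\nabla H$, and $c_0>0$ with $H(z)\geq c_0|z|^2$.

For $a\in\Z_m^\times$, an \emph{$a$-loop} is a map $\eta\colon\R\to\C^{n+1}$ with $\eta(s+1)=g^a\eta(s)$. We use the $L^2$ product over $[0,1]$. The operator $L=-i\,d/ds$ on $a$-loops has the eigenvalues $2\pi(a\ell_j/m+r)$, $r\in\Z$, and none of them is zero. Given $N\geq2\pi$, split the $a$-loops of class $H^{1/2}$ as $E\oplus W^+\oplus W^-$, according to the eigenvalues in $[-N,N]$, above $N$, and below $-N$. Let $E^-\subset E$ be the negative space of $L$. Its real dimension $d$ is positive and even.

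For $w\in L^\infty([0,1])$ with $\Lambda\|w\|_\infty<N$, the functional
\[
\mathcal A_w(\eta)=\tfrac12\langle L\eta,\eta\rangle-\int_0^1w\,H(\eta)\,ds
\]
is strongly convex along $W^+$ and strongly concave along $W^-$. The saddle point reduction of Amann and Zehnder \cite{AZ} produces the function
\[
F_w(v)=\min_{\eta^+\in W^+}\ \max_{\eta^-\in W^-}\mathcal A_w(v+\eta^++\eta^-),\qquad v\in E.
\]
It is $C^1$, positively homogeneous of degree two, and non-increasing in $w$. Both $F_w(v)$ and $\nabla F_w(v)$ are continuous in $(w,v)$. The critical points of $F_w$ correspond to the $a$-loops of the form $\eta(s)=\phi^{\int_0^sw}(\eta(0))$. Set
\[
X(w)=X_{a,N}(w)=\{v\in E;\ \|v\|=1,\ F_w(v)\leq0\}.
\]
Such sublevel sets go back to Givental \cite{Gi}. A number $t$ is \emph{regular} (for $a$) if $\phi^t(z)\neq g^az$ for all $z\neq0$. If $\int w$ is regular, then by homogeneity zero is a regular value of $F_w$ on the unit sphere.

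When $w\equiv t$ is constant, the circle $\T=\R/m\Z$ acts on $X(t)$ by time shifts, with finite stabilizers. The space $X(0)$ retracts equivariantly onto the unit sphere of $E^-$. For $k$ prime to $m$, the map $\eta\mapsto\eta(k\,\cdot)$ identifies the $a$-loops with the $ka$-loops fixed by $\Z_k\subset\T$, and $\mathcal A_{kt}(\eta(k\,\cdot))=k\mathcal A_t(\eta)$. Since the saddle point is unique, we obtain
\begin{equation}
\label{eq:fixed}
X_{ka,kN}(kt)^{\Z_k}=X_{a,N}(t).
\end{equation}

The next lemma is a twisted version of the bound on the length of bars in symplectic homology; cf.\ \cite{GS}.

\begin{lemma}
\label{lem:vanishing}
There is $C>0$, depending only on $\alpha$, with the following property. If $t'$ and $t$ are regular, $0\leq t'\leq t-C$ and $2\Lambda t<N$, then the inclusion $X(t')\subset X(t)$ induces zero in reduced cohomology.
\end{lemma}

\subsection{Critical circles}
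\label{sec:circles}

From now until the end of Section \ref{sec:technical}, $\alpha$ satisfies the hypotheses of Theorem \ref{thm:identity}. Since $\partial_tF_t(v)<0$ for $v\neq0$, the sets $X(t)$ are sublevel sets of the $\T$-invariant $C^1$ function of $v$ defined implicitly by $F_t(v)=0$. The element $g^a$ generates $G$, so a trajectory with $\ga(t)=g^a\ga(0)$ is a symmetric closed orbit. Hence the critical set consists of circles $C(\ga,k)\cong\T/\Z_k$, one for each pair
\[
\ga\in\Ps,\qquad k\geq1,\qquad k\equiv ah_\ga\pmod m .
\]
The critical value is $k\tau_\ga$. The function is smooth near these circles, because the corresponding loops avoid the origin. Write the Morse index of $C(\ga,k)$ as $d+\ind(\ga,k)$, and set
\[
S(a)=\sum_{j=0}^n\sigma_{\ell_j}(a).
\]
Call $C(\ga,k)$ \emph{bad} if $\ga$ is alternating and $k$ is even, and \emph{good} otherwise.

\begin{lemma}
\label{lem:index}
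The circles $C(\ga,k)$ are Morse--Bott non-degenerate. Let $\lambda_\ga$ be the mean index of $\ga$ divided by its period. There are finitely many irrational numbers $\theta_r$, depending only on $\ga$, such that
\begin{equation}
\label{eq:index}
\ind(\ga,k)+1=\lambda_\ga k\tau_\ga+2S(a)+\osc(\ga,k),\qquad\osc(\ga,k):=2\sum_r\sigma(k\theta_r).
\end{equation}
The negative bundle of $C(\ga,k)$ is orientable if and only if the circle is good. In that case $(-1)^{\ind(\ga,k)}=\ep_\ga$.
\end{lemma}

Thus, for regular $t$, the space $X(t)$ is built from $X(0)$ by attaching equivariant disk bundles, and it has the equivariant homotopy type of a finite $\T$-complex. With coefficients in a field of characteristic other than two, a bad circle contributes nothing to cohomology. A good circle contributes its Thom class $\vartheta$, of degree $d+\ind(\ga,k)$, and the class $\vartheta\omega$, where $\omega$ generates $H^1(C(\ga,k))$. If the characteristic does not divide $k$, its contribution to $\T$-equivariant cohomology is spanned by the Thom class alone.

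For fixed $\ga$ and $a$, the good values of $k$ form a progression $k\equiv k_0 \pmod{q_\ga}$ with $0<k_0<q_\ga$. Here $q_\ga=2m$ if $\ga$ is alternating, and $q_\ga=m$ otherwise. In both cases
\begin{equation}
\label{eq:k0}
\sigma_\ga(a)=\sigma(k_0/q_\ga).
\end{equation}
In the alternating case this follows from $\sigma(y)+\sigma(y+\frac12)=\sigma(2y)$, with $y=k_0/2m$. Therefore, for regular $t\geq 0$, the signed number of good circles below $t$ is
\begin{equation}
\label{eq:count}
\mathcal N(t):=\sum_{\substack{C(\ga,k)\text{ good}\\ k\tau_\ga<t}}\ep_\ga
=\sum_{\ga\in\Ps}\ep_\ga\Big(\frac{t}{q_\ga\tau_\ga}+\sigma_\ga(a)+\sigma\Big(\frac{t}{q_\ga\tau_\ga}-\frac{k_0}{q_\ga}\Big)\Big).
\end{equation}
The last term in each summand is periodic in $t$, with mean zero.

\subsection{The equality case of the Smith inequality}

Let $p$ be an odd prime, and use coefficients in $\F_p$. For a finite $\T$-complex $X$ with finite stabilizers, define
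\[
\mathcal E(X)=\sum_r(-1)^r\,r\dim H^r(X)+2\chi(X/\T).
\]

\begin{lemma}
\label{lem:smith}
Let $X'=X^{\Z_p}$. Then $\dim H^*(X')\leq\dim H^*(X)$. If equality holds, then $H^*_\T(X)\to H^*(X)$ is onto and $\mathcal E(X)=\mathcal E(X')$.
\end{lemma}

\section{Proof of Theorem \ref{thm:mult}}
\label{sec:mult}

We may assume that $\Ps$ is finite, so that \eqref{eq:identity} holds. It suffices to find a linear functional $\mathcal L$ on the odd functions on $\Z_m^\times$ such that $\mathcal L(\sigma_{\ell_j})=1$ for all $j$ and $|\mathcal L(\sigma_\ga)|\leq1$ for all $\ga$. Indeed, applying $\mathcal L$ to \eqref{eq:identity} then gives $\#\Ps\geq n+1$.

In case (i), change the generator so that all weights equal $1$. If $m$ is even, no orbit is alternating and $|\sigma_h(1)|\leq\frac12-\frac1m=\sigma_1(1)$. So we take $\mathcal L(f)=f(1)/\sigma_1(1)$.

If $m\geq5$ is odd, consider $3f(1)+f(2)$. As $\sigma_{-h}=-\sigma_h$, we may assume that $0<h=h_\ga<m/2$. By \eqref{eq:k0},
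\[
3\sigma_\ga(1)+\sigma_\ga(2)=
\begin{cases}
2-5h/m&\text{if $\ga$ is not alternating,}\\
3/2-5h/(2m)&\text{if $\ga$ is alternating and $h$ is odd,}\\
-5h/(2m)&\text{if $\ga$ is alternating and $h$ is even.}
\end{cases}
\]
Since $1\leq h\leq(m-1)/2$ and $m\geq5$, each of these numbers has absolute value at most $2-5/m$. This is the value for $f=\sigma_1$. So we take $\mathcal L(f)=(3f(1)+f(2))/(2-5/m)$.

In case (ii), let $\psi$ be an odd Dirichlet character modulo $m$. Then $\sum_a\psi(a)\sigma(a/m)$ is the value $L(0,\psi)$ of the Dirichlet $L$-function. As $m$ is a prime power, passing to the primitive character does not change this value, and it is non-zero by Dirichlet's theorem and the functional equation \cite[Chapter 4]{Wa}. Hence the translates $\sigma_h$ of $\sigma_1$, with one $h$ from each pair $\{h,-h\}$, form a basis of the odd functions.

No two weights are opposite, so we can define $\mathcal L(\sigma_h)=\pm1$ if $\pm h$ is a weight, and $\mathcal L(\sigma_h)=0$ otherwise. The equality $|\mathcal L(\sigma_h-\sigma_{h/2})|=2$ would force $h\equiv\pm\ell_i$ and $h/2\equiv\mp\ell_j$. Then $\ell_i+2\ell_j\equiv0$, which is excluded. \qed

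\section{Proof of Theorem \ref{thm:identity}}
\label{sec:identity}

\subsection{Idea of the proof}
The total Betti number of $X(t)$ is bounded, and by the Smith inequality it does not decrease under $p$-fold iteration. So it is constant on arbitrarily long intervals. This observation is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG1}, and builds on Shelukhin's work \cite{Sh}. They use dynamical convexity to show that the reduced cohomology is one-dimensional. We have no control over its dimension and use the equality case of the Smith inequality instead.

On the long intervals, each good circle raises the degree of one cohomology class by two. Averaging then shows that the two sides of \eqref{eq:identity} differ by an error term determined by $\mathcal E$. Both sides are odd in $a$. On the other hand, iteration preserves $\mathcal E$, and for $p\equiv-1\pmod m$ it exchanges $a$ and $-a$. Hence the error vanishes.

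\subsection{Proof of the theorem}
Fix an odd prime $p\equiv-1\pmod m$, which exists by Dirichlet's theorem, and use coefficients in $\F_p$. For regular $t$ with $0\leq 2\Lambda t<N$, set
\[
b_D(t)=\dim\widetilde H^{D+d-1}(X_{a,N}(t)),\qquad D\in\Z .
\]
The circle acts on $X(t)$ without fixed points, so $\chi(X(t))=0$. As $d$ is even, this means that
\begin{equation}
\label{eq:euler}
\sum_D(-1)^Db_D(t)=1.
\end{equation}
Equivariant Morse theory over $\Q$ gives $\chi(X(t)/\T)=d/2+\mathcal N(t)$. Together with \eqref{eq:euler}, this yields
\begin{equation}
\label{eq:E}
1-\mathcal E(X(t))=\sum_D(-1)^DD\,b_D(t)-2\mathcal N(t).
\end{equation}

\medskip
\noindent\textbf{Step 1: uniform bounds.}
Let $t>C+1$ and pick a regular $t'\in[t-C-1,t-C]$. By Lemma \ref{lem:vanishing}, $\widetilde H^*(X(t))$ is a quotient of $H^*(X(t),X(t'))$. The number of critical circles in this window is bounded, because $\Ps$ is finite. For $t\leq C+1$, the total number of circles below $t$ is bounded. Hence $\sum_Db_D(t)$ is bounded independently of $a$, $N$ and $t$. Moreover, by \eqref{eq:index} there is a constant $C_1$, also independent of these data, such that for $t>C+1$
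\begin{equation}
\label{eq:window}
b_D(t)\neq0\ \Longrightarrow\ |D-\lambda_\ga t|<C_1\ \text{ for some }\ga\in\Ps .
\end{equation}
We take $C_1$ so large that $\ind(\ga,k)$ and $\ind(\ga,k)+2$ are always within $C_1$ of $\lambda_\ga k\tau_\ga$.

\medskip
\noindent\textbf{Step 2: the stable range.}
Fix $a\in\Z_m^\times$ and $N_0>\max\{2\Lambda,2\pi\}$. For $j\geq0$ and $x\in(0,1)$, set
\[
a_j=p^ja=(-1)^ja,\qquad X_j(x)=X_{a_j,\,p^jN_0}(p^jx).
\]
By \eqref{eq:fixed}, $X_{j+1}(x)^{\Z_p}=X_j(x)$. Call $x$ regular at level $j$ if $p^jx$ is regular for $a_j$. It is then regular at all lower levels.

By Step 1, $\dim H^*(X_j(x))$ attains a maximum $M$ over all $j$ and all $x$ regular at level $j$. Suppose that it is attained at level $j_0$. It is then attained on a closed interval $J\subset(0,1)$, of positive length, consisting of regular values at level $j_0$. On $J$, the number $\mathcal E(X_{j_0}(x))$ is a constant, which we write as $1-e$. Lemma \ref{lem:smith} and the maximality of $M$ give
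\begin{equation}
\label{eq:stable}
\dim H^*(X_j(x))=M,\qquad\mathcal E(X_j(x))=1-e
\end{equation}
for all $j\geq j_0$ and all $x\in J$ regular at level $j$. For $j>j_0$ they also show that every class in $H^*(X_j(x))$ has a $\T$-equivariant extension.

\medskip
\noindent\textbf{Step 3: crossing a critical value.}
Let $x\in J$ be a critical value at a level $j\geq j_0$. Set $X^\pm=X_j(x\pm\delta)$ with $\delta>0$ small. The space $H^*(X^+,X^-)$ has a basis $\vartheta_y,\vartheta_y\omega_y$, where $y$ runs over the good circles with this critical value. Let $B$ be the image of the connecting map $\partial\colon H^*(X^-)\to H^{*+1}(X^+,X^-)$. We claim that
\begin{equation}
\label{eq:claim}
B=\operatorname{span}\{\vartheta_y\}.
\end{equation}
By \eqref{eq:stable} and exactness, $B$ has half the dimension of $H^*(X^+,X^-)$. So it suffices to show that no element of $B$ has a component along $\vartheta_y\omega_y$.

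We use induction on $j$. At level $j_0$ there are no critical values in $J$. Let $j>j_0$ and $b=\partial v\in B$. By Step 2, $v$ has an equivariant extension $\tilde v$, and $\tilde b=\partial\tilde v$ extends $b$. Consider a good circle $y=C(\ga,k)$. If $p\nmid k$, its equivariant contribution is spanned by the Thom class, so the $y$-component of $b$ is a multiple of $\vartheta_y$.

If $p\mid k$, then $\Z_p$ fixes $y$ pointwise, and $y$ is identified with the good circle $y'=C(\ga,k/p)$ at level $j-1$. Regard $\tilde b$ as a $\Z_p$-equivariant class. Its $y$-component is
\[
\tilde\vartheta_y\,(1\otimes f_0+\omega_y\otimes f_1),\qquad f_0,f_1\in H^*(B\Z_p),
\]
where $\tilde\vartheta_y$ is the equivariant Thom class. The negative bundle of $y$ is the sum of that of $y'$ and a bundle without non-zero fixed vectors. Since $p$ is odd and the base is a circle, the latter is a sum of trivial complex line bundles on which $\Z_p$ acts by non-trivial characters. Its equivariant Euler class is therefore $cu^r$, where $c\neq0$ and $u$ generates $H^2(B\Z_p)$. So the restriction of $\tilde b$ to the fixed pair has $y'$-component
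\[
c\,\vartheta_{y'}(1\otimes u^rf_0+\omega_{y'}\otimes u^rf_1).
\]
By naturality of $\partial$, this restriction lies in $B'\otimes H^*(B\Z_p)$, where $B'$ is the image of the connecting map at level $j-1$. The induction hypothesis gives $u^rf_1=0$, and so $f_1=0$. This proves \eqref{eq:claim}.

In terms of Betti numbers, \eqref{eq:claim} says the following. On the interval $I_j=p^jJ$,
\begin{equation}
\label{eq:rule}
\text{each good circle lowers $b_{\ind(\ga,k)}$ by one and raises $b_{\ind(\ga,k)+2}$ by one.}
\end{equation}
Here and below, $b_D$ and $\mathcal N$ refer to the class $a_j$ and $N=p^jN_0$.

\medskip
\noindent\textbf{Step 4: averaging.}
Let $j\to\infty$. The length $|I_j|$ and the endpoints of $I_j$ are then comparable to $p^j$. Let $\lambda$ run over the distinct values of the $\lambda_\ga$. For large $j$ and $t\in I_j$, the windows $\{D;\ |D-\lambda t|<C_1\}$ are far apart. By \eqref{eq:window} they contain every $D$ with $b_D(t)\neq0$. Let $\sum^\lambda$ denote summation over the window of $\lambda$. A circle $C(\ga,k)$ affects only the window of $\lambda_\ga$.

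By \eqref{eq:rule}, $M_\lambda=\sum^\lambda b_D(t)$ is constant on $I_j$. Also, $\sum^\lambda D\,b_D(t)$ increases by two at each good circle with $\lambda_\ga=\lambda$. The number of these circles in $I_j$ grows linearly with $|I_j|$. But $\sum^\lambda D\,b_D(t)=M_\lambda\lambda t+O(1)$. Hence $\lambda>0$, which is the first assertion of the theorem.

Now consider the moments
\[
m_r^\lambda(t)=\sum\nolimits^\lambda(-1)^Db_D(t)\,\big(D-\lambda t-2S(a_j)\big)^r,\qquad r=0,1,2 .
\]
They are bounded uniformly in $j$ and $t$. The integer $m_0^\lambda$ is constant on $I_j$, and $\sum_\lambda m_0^\lambda=1$ by \eqref{eq:euler}. Between critical values, $\frac{d}{dt}m_2^\lambda=-2\lambda m_1^\lambda$. By \eqref{eq:index} and \eqref{eq:rule}, a good circle with $\lambda_\ga=\lambda$ changes $m_2^\lambda$ by
\[
\ep_\ga\big((\osc(\ga,k)+1)^2-(\osc(\ga,k)-1)^2\big)=4\ep_\ga\osc(\ga,k).
\]
Summing over these circles in $I_j$, we find that
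\[
2\lambda\int_{I_j}m_1^\lambda\,dt=4\sum\ep_\ga\osc(\ga,k)+O(1)=o(|I_j|).
\]
The last equality follows from Weyl's equidistribution theorem: the $\theta_r$ are irrational, the good $k$ form a progression, and $\sigma$ has mean zero. Since $\lambda\neq0$, the average of $m_1^\lambda$ over $I_j$ tends to zero.

By \eqref{eq:E} and \eqref{eq:stable}, we have on $I_j$
\[
\sum_\lambda m_1^\lambda(t)+t\sum_\lambda\lambda m_0^\lambda+2S(a_j)=e+2\mathcal N(t).
\]
Substitute \eqref{eq:count}. The terms linear in $t$ have total coefficient
\[
K_j=\sum_\lambda\lambda m_0^\lambda-2\sum_\ga\frac{\ep_\ga}{q_\ga\tau_\ga},
\]
and all other terms are bounded. As $K_j$ takes only finitely many values, it vanishes for large $j$. Averaging over $I_j$ now gives
\[
e=2S(a_j)-2\sum_{\ga\in\Ps}\ep_\ga\sigma_\ga(a_j)+o(1).
\]
Recall that $a_j=(-1)^ja$ and that $S$ and $\sigma_\ga$ are odd. Letting $j\to\infty$ through even and through odd values, we get
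\[
e=2\Big(S(a)-\sum_\ga\ep_\ga\sigma_\ga(a)\Big)=-e .
\]
This proves \eqref{eq:identity}. \qed

\section{Proofs of technical lemmas}
\label{sec:technical}

\subsection{Proof of Lemma \ref{lem:vanishing}}
Consider pairs of functions $w\leq w'$ as in Section \ref{sec:reduction}, with regular integrals. We first show that the vanishing of $\widetilde H^*(X(w'))\to\widetilde H^*(X(w))$ is a locally constant property of the pair.

Let $w_0$ have regular integral. Choose a vector field on the unit sphere along which $F_{w_0}$ increases strictly near its zero set. For $w$ close to $w_0$, the zero set of $F_w$ lies in a fixed collar and meets each flow line of the collar once. So every inclusion between such sets $X(w)$ is a homotopy equivalence. Now let $(w,w')$ be $\delta$-close to $(w_0,w_0')$, with $\delta$ small. The inclusion $X(w_0-\delta)\subset X(w_0'+\delta)$ factors through $X(w)\subset X(w')$ and through $X(w_0)\subset X(w_0')$, with homotopy equivalences at both ends. This proves local constancy.

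By linear interpolation, which keeps the integrals fixed, we may therefore replace the constants $t'$ and $t$ by
\[
w=2t'\,\mathbf 1_{[1/2,1]},\qquad w'=w+2(t-t')\,\mathbf 1_{[0,1/2]} .
\]
Fix a smooth curve $\zeta\colon[0,1]\to\C^{n+1}$, supported in $(0,1/2)$, with $A:=\frac12\langle L\zeta,\zeta\rangle>0$. Extend it to an $a$-loop. For an $a$-loop $\eta$ and $r\in\R$, put $\eta_r=\eta+r\zeta$. Then
\begin{align*}
\mathcal A_{w'}(\eta_r)-\mathcal A_w(\eta)&=r\langle L\zeta,\eta_r\rangle-r^2A-2(t-t')\int_0^{1/2}H(\eta_r)\,ds\\
&\leq r^2\Big(\frac{\|L\zeta\|^2}{8Cc_0}-A\Big),
\end{align*}
because $L\zeta$ is supported in $[0,1/2]$. Choose $C$ so that the right-hand side is at most $-r^2A/2$.

Let $\zeta_0$ be the projection of $\zeta$ to $E$. The min-max defining $F$ is invariant under translations in $W^\pm$, so
\[
F_{w'}(v+r\zeta_0)\leq F_w(v)-r^2A/2 .
\]
For $v\in X(w)$ and $r\in(0,1]$, it follows that $F_{w'}((1-r)v+r\zeta_0)<0$. In particular, this vector is non-zero. Normalizing it contracts $X(w)$ to a point inside $X(w')$. \qed

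\subsection{Proof of Lemma \ref{lem:index}}
Write $\tau=\tau_\ga$, and choose an integer $c$ with $ch_\ga\equiv1\pmod m$. Then $\ga(t+\tau)=g^c\ga(t)$ and $kc\equiv a$. Set
\[
R(t)=\operatorname{diag}\big(e^{2\pi ic\ell_jt/(m\tau)}\big),\qquad\Phi(t)=R(t)^{-1}\,d\phi^t(\ga(0)).
\]
Since $R(\tau)=g^c$ commutes with the flow, $\Phi(t+\tau)=\Phi(t)\Phi(\tau)$. By homogeneity, $\Phi(\tau)$ is the identity on the plane spanned by $\ga(0)$ and $\dot\ga(0)$. On the symplectic complement, which is the contact hyperplane, it equals $P_\ga$. So $\Phi|_{[0,\tau]}$ is homotopic with fixed endpoints to the sum of the constant path in $\mathrm{Sp}(2)$ and a path $\Phi_0$ in $\mathrm{Sp}(2n)$ ending at $P_\ga$.

The kernel of the Hessian of $F_{k\tau}$ is isomorphic to $\ker(\Phi(\tau)^k-I)$. It thus consists of the radial and time-shift directions only, which proves non-degeneracy.

The number $\ind(\ga,k)$ is the Morse index of the second variation of $\mathcal A_{k\tau}$ relative to that of $L$. The substitution $\eta(s)=R(k\tau s)\tilde\eta(s)$ turns $a$-loops into ordinary loops. For these, a relative Morse index is a difference of Conley--Zehnder indices \cite[Chapter 6]{Lo}. The constant path in $\mathrm{Sp}(2)$ has index $-1$, so
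\begin{equation}
\label{eq:relative}
\ind(\ga,k)=\mu(\Phi|_{[0,k\tau]})-\mu(R^{-1}|_{[0,k\tau]})=\mu(\Phi_0^k)-1+\sum_{j=0}^n\big(2\lfloor kc\ell_j/m\rfloor+1\big).
\end{equation}
The last sum equals $2kc\sum_j\ell_j/m+2S(a)$. No eigenvalue of $P_\ga$ is a root of unity, so the iteration formula \cite[Chapter 8]{Lo} reads
\[
\mu(\Phi_0^k)=k\widehat\mu(\Phi_0)+2\sum_r\sigma(k\theta_r),
\]
where the $\theta_r$ are irrational and $\widehat\mu$ is the mean index. This gives \eqref{eq:index}, since the mean index of $\ga$ is $m\widehat\mu(\Phi_0)+2c\sum_j\ell_j$.

By \eqref{eq:relative},
\[
(-1)^{\ind(\ga,k)}=(-1)^{\mu(\Phi_0^k)-n}=\sign\det(I-P_\ga^k).
\]
This sign is $\ep_\ga$ for odd $k$, and $\ep_\ga\sign\det(I+P_\ga)$ for even $k$. Note that $k$ can be even only if $m$ is odd.

Finally, the monodromy of the negative bundle is a generator of the stabilizer $\Z_k$. It preserves orientation if and only if its fixed subspace has even codimension. By the identification behind \eqref{eq:fixed}, that subspace is the negative space of $C(\ga,1)$. Since $d$ is always even, the codimension has the parity of $\ind(\ga,k)-\ind(\ga,1)$. This is even exactly for the good circles. \qed

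\subsection{Proof of Lemma \ref{lem:smith}}
The graded $\F_p[u]$-module $H^*_\T(X)$ is finitely generated. If it has rank $\rho$ and $\nu$ cyclic torsion summands, the Gysin sequence gives $\dim H^*(X)=\rho+2\nu$. Denote ordinary and equivariant Poincar\'e series by $P$ and $P_\T$, in the variable $y$.

The Borel construction of $X'$ for $\Z_p$ is $X'\times B\Z_p$. It is a circle bundle over the Borel construction for $\T$, with Euler class $pu=0$. Hence $P(X')/(1-y)=(1+y)P_\T(X')$. In particular, $H^*_\T(X')$ has rank $\dim H^*(X')$.

Outside $X'$, the stabilizers have order prime to $p$. So $H^*_\T(X,X')=H^*(X/\T,X'/\T)$, which is finite-dimensional. Therefore $\rho=\dim H^*(X')$, and the inequality follows.

In the case of equality, $H_\T^*(X)$ is free. It then surjects onto $H^*(X)$ and injects into $H^*_\T(X')$, and $P_\T(X)=P(X)/(1-y^2)$. The exact sequence of the pair gives
\[
P(X')-P(X)=(y^{-1}-y)\,P(X/\T,X'/\T).
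\]
Apply $y\,\frac{d}{dy}$ and set $y=-1$. The right-hand side becomes $2\chi(X/\T)-2\chi(X'/\T)$, and we obtain $\mathcal E(X)=\mathcal E(X')$. \qed

\section{Proof of Theorem \ref{thm:example}}
\label{sec:example}

For a contact form $\alpha$, let $T_{\min}(\alpha)$ be the smallest period of a closed orbit. Let $\varrho(z)$ be the asymptotic growth rate, per unit time, of the mean index of the linearized flow along the trajectory of $z$. Let $\bar\varrho(\alpha)$ be its average with respect to the contact volume. Both numbers are unchanged under $\alpha\mapsto\varphi^*\alpha$. Up to a dimensional constant, $\bar\varrho(\alpha)$ is the Ruelle invariant of the domain bounded by $\Sigma_\alpha$, divided by its volume. Chaidez and Edtmair \cite[Theorem 1.12]{CE2} proved that there is a constant $C_n$ such that
\begin{equation}
\label{eq:CE}
T_{\min}(\alpha)\,\bar\varrho(\alpha)\leq C_n\quad\text{for every convex }\alpha .
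\end{equation}

Let $U=\{x\in\C^n;\ \pi|x|^2<1\}$. The map $(x,\theta)\mapsto e^{2\pi i\theta}\big((1/\pi-|x|^2)^{1/2},x\big)$ identifies $U\times\R/\Z$ with the part $\{z_0\neq0\}$ of the round sphere, and $\beta$ with $d\theta+\lambda_0$. Fix a smooth non-decreasing function $\psi\colon[0,\infty)\to(-\infty,0]$ with $\psi'=1$ on $[0,1/2]$ and $\psi=0$ on $[1,\infty)$. Given $A>0$ and a small $\delta>0$, set $h(I)=A\delta\,\psi(I/\delta)$.

Choose a maximal set of points $x_\nu\in\frac12U$ at mutual distance at least $2\sqrt{\delta/\pi}$. Write $I_\nu=\pi|x-x_\nu|^2$. The open balls $\{I_\nu<\delta\}$ are disjoint, and the balls of twice the radius cover $\frac12U$. Hence the balls $\{I_\nu\leq\delta/2\}$ occupy a fraction of the volume of $U$ bounded below by a positive constant depending only on $n$. Define
\[
f=\sum_\nu h(I_\nu),\qquad\alpha=\beta/(1+f).
\]
This form is Hopf-invariant. For fixed $A$, we have $\|f\|_{C^1}=O(\delta^{1/2})$ and $\|f\|_{C^2}=O(1)$. By interpolation, $\alpha\to\beta$ in $C^{1,\kappa}$ as $\delta\to0$.

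Outside the balls $\{I_\nu<\delta\}$, the Reeb flow and its linearization are those of $\beta$, and (ii) holds. Over one of the balls, we add a linear function of $x$ to $\theta$ and translate, so that $x_\nu=0$. With $I=\pi|x|^2$, the Reeb flow is then
\[
x(t)=e^{2\pi ih'(I)t}x(0),\qquad\dot\theta=1+h(I)-Ih'(I).
\]
For small $\delta$ we have $0<\dot\theta\leq1$. A closed orbit therefore winds $q\geq1$ times in $\theta$, and $T_{\min}(\alpha)\geq1$.

Trivialize the contact structure by projecting it to $U$. The linearized flow becomes
\[
\Gamma(t)=e^{2\pi ih'(I)t}(\mathrm{Id}+tZ),
\]
where $Z$ has square zero and rank at most one, and $Z=0$ if $x=0$ or $h''(I)=0$. Passing to a trivialization over a capping disk adds $2(n+1)$ to the index for each turn in $\theta$; see \cite[Lemma 6.1]{GM}. So a closed orbit has index $\mu=2(n+1)q+\mu(\Gamma)$.

Suppose that $x=0$ or $h'(I)=0$. Then $Z=0$, because $h'\geq0$ forces $h''=0$ at an interior zero of $h'$. Thus $\mu(\Gamma)\geq-n$ and $b_\pm=0$. Otherwise, $x(t)$ makes $k\geq1$ full turns, so $\mu(\Gamma)\geq2nk-n\geq n$ and $b_+\leq1$. In both cases (ii) holds.

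Finally, the same formulas give
\[
\varrho=2(n+1)\dot\theta+2nh'(I)
\]
over the balls, and $\varrho=2(n+1)$ elsewhere. So $\varrho>0$ everywhere, and $\varrho\geq2nA$ over each ball $\{I_\nu\leq\delta/2\}$. For small $\delta$, the contact volume form of $\alpha$ is uniformly close to that of $\beta$. Hence $\bar\varrho(\alpha)\geq c_nA$, where $c_n>0$ depends only on $n$. Choose $A>C_n/c_n$ and then $\delta$ small. The form $\alpha$ violates \eqref{eq:CE}, which proves (iii). \qed

\begin{thebibliography}{CGG2}

\bibitem[ABHS]{ABHS} A. Abbondandolo, B. Bramham, U. Hryniewicz, P. Salom\~ao, \emph{Systolic ratio, index of closed orbits and convexity for tight contact forms on the three-sphere}, arXiv:1710.06193.

\bibitem[ALM]{ALM} M. Abreu, H. Liu, L. Macarini, \emph{Symmetric periodic Reeb orbits on the sphere}, arXiv:2211.16470.

\bibitem[AM]{AM} M. Abreu, L. Macarini, \emph{Multiplicity of closed Reeb orbits on contact manifolds with periodic equivariant symplectic homology}, arXiv:2607.01219.

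\bibitem[AZ]{AZ} H. Amann, E. Zehnder, \emph{Nontrivial solutions for a class of nonresonance problems and applications to nonlinear differential equations}, Ann. Scuola Norm. Sup. Pisa \textbf{7} (1980), 539--603.

\bibitem[CE1]{CE1} J. Chaidez, O. Edtmair, \emph{3D convex contact forms and the Ruelle invariant}, arXiv:2012.12869.

\bibitem[CE2]{CE2} J. Chaidez, O. Edtmair, \emph{The Ruelle invariant and convexity in higher dimensions}, arXiv:2205.00935.

\bibitem[CGG1]{CGG1} E. \c{C}ineli, V. Ginzburg, B. G\"urel, \emph{Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures}, arXiv:2410.13093.

\bibitem[CGG2]{CGG2} E. \c{C}ineli, V. Ginzburg, B. G\"urel, \emph{Filtered symplectic homology and closed Reeb orbits}, arXiv:2606.13372.

\bibitem[CGH]{CGH} D. Cristofaro-Gardiner, M. Hutchings, \emph{From one Reeb orbit to two}, J. Differential Geom. \textbf{102} (2016), 25--36.

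\bibitem[DLLW]{DLLW} H. Duan, H. Liu, Y. Long, W. Wang, \emph{Generalized common index jump theorem with applications to closed characteristics on star-shaped hypersurfaces and beyond}, J. Funct. Anal. \textbf{286} (2024).

\bibitem[FZ]{FZ} Z. Fan, Z. Zhao, \emph{A mean index criterion for multiple closed characteristics}, arXiv:2611.30783.

\bibitem[GGM]{GGM} V. Ginzburg, B. G\"urel, L. Macarini, \emph{Multiplicity of closed Reeb orbits on prequantization bundles}, arXiv:1703.04054.

\bibitem[GHHM]{GHHM} V. Ginzburg, D. Hein, U. Hryniewicz, L. Macarini, \emph{Closed Reeb orbits on the sphere and symplectically degenerate maxima}, arXiv:1210.5037.

\bibitem[GM]{GM} V. Ginzburg, L. Macarini, \emph{Dynamical convexity and closed orbits on symmetric spheres}, arXiv:1912.04882.

\bibitem[GS]{GS} V. Ginzburg, J. Shon, \emph{On the filtered symplectic homology of prequantization bundles}, Internat. J. Math. \textbf{29} (2018).

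\bibitem[Gi]{Gi} A. Givental, \emph{Nonlinear generalization of the Maslov index}, Adv. Soviet Math. \textbf{1} (1990), 71--103.

\bibitem[HL]{HL} X. Hu, Y. Long, \emph{Closed characteristics on non-degenerate star-shaped hypersurfaces in $\R^{2n}$}, Sci. China Ser. A \textbf{45} (2002), 1038--1052.

\bibitem[LLZ]{LLZ} C. Liu, Y. Long, C. Zhu, \emph{Multiplicity of closed characteristics on symmetric convex hypersurfaces in $\R^{2n}$}, arXiv:math/0109171.

\bibitem[Li]{Li} H. Liu, \emph{Multiplicity and stability of closed characteristics on compact convex P-cyclic symmetric hypersurfaces in $\R^{2n}$}, arXiv:2102.06832.

\bibitem[Lo]{Lo} Y. Long, \emph{Index theory for symplectic paths with applications}, Birkh\"auser, 2002.

\bibitem[Sh]{Sh} E. Shelukhin, \emph{On the Hofer--Zehnder conjecture}, Ann. of Math. \textbf{195} (2022), 775--839.

\bibitem[Vi]{Vi} C. Viterbo, \emph{Equivariant Morse theory for starshaped Hamiltonian systems}, Trans. Amer. Math. Soc. \textbf{311} (1989), 621--655.

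\bibitem[Wa]{Wa} L. Washington, \emph{Introduction to cyclotomic fields}, second edition, Springer, 1997.

\end{thebibliography}

\end{document}
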